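\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Cantor}{2^{\N}}
\newcommand{\Sacks}{\mathbb{S}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\leT}{\le_T}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ZFC}{\mathtt{ZFC}}
\newcommand{\CH}{\mathtt{CH}}
\newcommand{\code}[1]{\ulcorner #1 \urcorner}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}

\title[Large antichains and Sacks's conjecture]
  {On large antichains of Turing degrees and the independence of
  Sacks's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that $\ZFC$ does not decide Sacks's 1963 conjecture that every
  locally countable partial order of cardinality continuum embeds into
  Turing reducibility. The conjecture holds if the dominating number is
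  the continuum. It fails, already for a Borel partial order of height
  three, after forcing with a countable-support product of Sacks
  forcing.
\end{abstract}

\maketitle

\section*{Introduction}

An \emph{antichain} for a quasi-order is a set of pairwise incomparable
points, and an \emph{embedding} of a partial order into a quasi-order is
a function that preserves and reflects the order. A quasi-order is
\emph{locally countable} if each point has only countably many
predecessors. The \emph{height} of a partial order is the supremum of
the sizes of its chains. We refer to elements of $\Cantor$ as
\emph{reals}, and use $\leT$ and $\oplus$ for Turing reducibility and
join.

By a theorem of Harrington--Marker--Shelah \cite[Theorem 5.1]{HMS},
which Miller--Vidny\'{a}nszky \cite[Theorem 1]{MV} extended to the
co-analytic case, a Borel quasi-order with an uncountable antichain has
a perfect antichain. This settles when the simplest partial order of
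cardinality continuum embeds into a definable quasi-order. The classical
instance of the same problem for other large partial orders concerns the
locally countable Borel quasi-order $\leT$. Sacks \cite{Sacks61} showed
that every locally countable partial order of cardinality at most
$\aleph_1$ embeds into $\leT$. \emph{Sacks's conjecture} \cite{Sacks63}
is the assertion that $\aleph_1$ can be replaced with $2^{\aleph_0}$.

The conjecture follows from $\CH$, and to our knowledge it has remained
open whether it is provable in $\ZFC$. Groszek--Slaman \cite{GS83}
showed that the variant for upper semilattices and join-preserving
embeddings consistently fails. Higuchi--Lutz \cite{HL} proved the
conjecture for partial orders of height two, and found a locally
countable Borel partial order of height three with no \emph{Borel}
embedding into $\leT$. The latter result rests on a basis theorem of
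Lutz--Siskind \cite{LS}, which refines one of Groszek--Slaman
\cite{GS98}: if $u$ computes each point of a countable dense subset of a
perfect set $K$, then every real is computable from $u$ and four points
of $K$. This does not apply to arbitrary embeddings, whose ranges need
not contain perfect sets.

We say that a set $Y$ of reals \emph{shatters} a $\leT$-antichain $X$ if
every non-empty countable subset of $X$ has the form $\{x \in X \mid x
\leT y\}$ for some $y \in Y$. Let $\Sacks_\kappa$ denote the
countable-support product of $\kappa$ copies of Sacks forcing. In
\S\S\ref{messages}--\ref{shattered}, we obtain a basis theorem in which
cardinality takes the place of perfectness:

\begin{theorem} \label{main:basis}
  Suppose that $\CH$ holds and $\kappa \ge \aleph_2$. Then
  $\Sacks_\kappa$ forces that if $Y$ shatters a $\leT$-antichain of
  cardinality at least $\aleph_2$, then every real is computable from
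  the join of three elements of $Y$.
\end{theorem}

\noindent
The proof borrows the coding mechanism behind the theorem of
Lutz--Siskind, but runs it for only finitely many steps at a time.
Countable support lets us write a finite message into each of infinitely
many quadruples from the antichain \emph{after} an upper bound for the
quadruples has been chosen. The sequence of messages must lie in the
ground model, so it cannot say where the upper bound stores the
quadruples. That information is carried by a shattered subset of the
antichain, and each message explains how to read the part of this subset
that locates the next message.

Let $P_3$ denote the partial order on the disjoint union of $\Cantor$,
$(\Cantor)^\N$, and $((\Cantor)^\N)^3$ generated by placing each real
below the sequences in which it occurs, and each sequence below the
triples in which it occurs. This is essentially the example of
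\cite{HL}. It is Borel, locally countable, and of height three, which is
the least possible height of a counterexample to the conjecture. In
\S\ref{shattered}, we deduce:

\begin{theorem} \label{main:failure}
  Suppose that $\CH$ holds and $\kappa \ge \aleph_2$. Then
  $\Sacks_\kappa$ forces that $P_3$ does not embed into $\leT$. In
  particular, if $\ZFC$ is consistent, then it does not prove Sacks's
  conjecture.
\end{theorem}

The \emph{dominating number} $\dd$ is the least cardinality of a subset
of $\N^\N$ that is cofinal under eventual domination. In
\S\ref{embeddings}, we extend Sacks's positive result:

\begin{theorem} \label{main:embedding}
  Every locally countable partial order of cardinality at most $\dd$
  embeds into $\leT$.
\end{theorem}

\noindent
The bound $\dd$ cannot be raised to $\dd^+$, even when $\dd <
2^{\aleph_0}$, since $\dd = \aleph_1$ and $2^{\aleph_0} = \aleph_2$ in
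the model of Theorem \ref{main:failure} with $\kappa = \aleph_2$. As
$\dd = 2^{\aleph_0} = \aleph_2$ in the Cohen model (see \cite{Blass}),
Sacks's conjecture is independent of $\ZFC + 2^{\aleph_0} = \aleph_2$.

Our base theory is $\ZFC$.

\section{Messages} \label{messages}

The conditions of $\Sacks_\kappa$ are the functions $p$ from countable
subsets of $\kappa$ to non-empty perfect subtrees of $2^{<\N}$, where $q
\le p$ if $\dom q \supseteq \dom p$ and $q(i) \subseteq p(i)$ for all $i
\in \dom p$. We use $[p]$ to denote the compact set $\prod_{i \in \dom
p} [p(i)]$, where $[p(i)]$ is the set of branches through $p(i)$. In
this section and the next, $V$ satisfies $\CH$, $\kappa \ge \aleph_2$,
$G$ is $\Sacks_\kappa$-generic over $V$, and $g = (g_i)_{i < \kappa}$ is
the generic sequence of reals, so that $g \res \dom p \in [p]$ for all
$p \in G$. Compact sets and continuous functions from $V$ are
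reinterpreted in $V[G]$ as usual, and we omit the dots and checks on
names.

We need the following standard facts (see \cite{Baumgartner}). The
forcing $\Sacks_\kappa$ preserves cardinals and forces that
$2^{\aleph_0} \ge \kappa$, with equality if $\kappa^{\aleph_0} =
\kappa$. Given $n \in \N$, a finite set $F \subseteq \dom p$, and
$\sigma \in (2^n)^F$, let $p * \sigma$ be the condition obtained from
$p$ by following $\sigma(i)$ through the first $n$ splittings of $p(i)$,
for each $i \in F$. These $2^{n|F|}$ conditions form a maximal antichain
below $p$, and the sets $[p * \sigma]$ form a clopen partition of $[p]$.
Write $q \le_{F,n} p$ if $q * \sigma \le p * \sigma$ for all $\sigma \in
(2^n)^F$. If $r \le p * \sigma$, then there exists $q \le_{F,n} p$ with
$q * \sigma = r$. If $p_{n+1} \le_{F_n,n} p_n$ and $F_n \subseteq
F_{n+1}$ for all $n$, and $\bigcup_n F_n = \bigcup_n \dom p_n$, then
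there is a condition $q$ such that $q \le_{F_n,n} p_{n+1}$ for all $n$.

\begin{lemma} \label{fusion}
  Suppose that $p \in \Sacks_\kappa$.
  \begin{enumerate}
    \item If $p$ forces that $x$ is a real, then there exist $q \le p$
      and a continuous function $f \colon [q] \to \Cantor$ such that $q$
      forces that $x = f(g \res \dom q)$.
    \item If $p$ forces that $y$ is a sequence of elements of $V$, then
      there exist $q \le p$ and sets $\Sigma_n$ of size at most
      $2^{n^2}$ such that $q$ forces that $y(n) \in \Sigma_n$ for all
      $n \in \N$.
    \item If $(T_n)_{n \in \N}$ is a sequence of partial orders, $t_n
      \in T_n$, and $p$ forces that $D_n$ is a dense open subset of
      $T_n$ for all $n \in \N$, then there exist $q \le p$ and $t_n' \le
      t_n$ such that $q$ forces that $t_n' \in D_n$ for all $n \in \N$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Construct a sequence $(p_n)_{n \in \N}$ as above, with $p_0 = p$ and
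  $|F_n| \le n$. To pass from $p_n$ to $p_{n+1}$, strengthen the part of
  the condition corresponding to each $\sigma \in (2^n)^{F_n}$ in turn.
  For (1), make it decide $x(n)$. For (2), make it decide $y(n)$. For
  (3), make it force some element of $T_n$ below the previously chosen
  one into $D_n$, starting from $t_n$, and let $t_n'$ be the last
  element so chosen.
\end{proof}

\noindent
By (2), every function in $\N^\N \cap V[G]$ is bounded everywhere by one
in $V$. In particular, $\dd = \aleph_1$ in $V[G]$.

Let $(\Phi_e)_{e \in \N}$ be a standard enumeration of the
$\{0,1\}$-valued Turing functionals. An \emph{index} of $x$ in $u$ is a
number $e$ for which $\Phi_e^u = x$. We say that $\Phi_e^u$ \emph{agrees
with $x$ below $L$} if $\Phi_e^u(k)$ converges to $x(k)$ for all $k <
L$. For distinct reals $x$ and $y$, let $\Delta(x, y)$ be the least $k$
with $x(k) \neq y(k)$. We use $\code{\cdot}$ for a computable coding of
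hereditarily finite objects by natural numbers.

A \emph{key} is a pair $(E, L) \in \N \times \N$. The following
procedure, a finite form of the one in \cite{LS}, has as oracles a real
$u$ and a quadruple $y = (y_i)_{i < 4}$ of reals, and takes a key as
input. It runs in rounds $t = 0, 1, \ldots$. The indices $0$ and $1$ are
\emph{active} in even rounds, and $2$ and $3$ are active in odd rounds.
In round $t$, with current key $(E, L)$, do the following.
\begin{itemize}
  \item For each active $i$, search for some $e \le E$ such that
    $\Phi_e^u$ agrees with $y_i$ below $L$. Then compute $\Phi_e^u(0),
    \Phi_e^u(1), \ldots$ until reaching the least $\delta_i$ with
    $\Phi_e^u(\delta_i) \neq y_i(\delta_i)$.
  \item Let $i < i'$ be the active indices. If $\delta_{i'} < \delta_i$,
    then halt with output $t$. Otherwise, proceed to the next round with
    the key $(\delta_i, \delta_{i'})$.
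\end{itemize}
We write $\Psi(u, y, k)$ for the output, if there is one, on the input
$k$.

Most of the work lies in the following guessing principle:

\begin{theorem} \label{guessing}
  The following holds in $V[G]$. Suppose that $(x_\alpha)_{\alpha <
  \omega_2}$ is an injective sequence of reals, $U$ assigns to each
  countably infinite set $A \subseteq \omega_2$ a real computing
  $x_\alpha$ for all $\alpha \in A$, and $M$ assigns to each function $a
  \colon \N \times 4 \to \omega_2$ a sequence $M_a \in \N^\N \cap V$.
  Then there exist such $A$ and $a$, as well as keys $k_n$, for which
  \[
    \Psi\bigl(U(A), (x_{a(n,i)})_{i < 4}, k_n\bigr)
      = \code{(M_a(n), k_{n+1})}
    \quad \text{for all } n \in \N.
  \]
\end{theorem}

\begin{proof}
  Work in $V$, and suppose that $p$ forces the hypotheses. We will find
  an extension of $p$ that forces the conclusion.

  For each $\alpha < \omega_2$, Lemma \ref{fusion} yields $p_\alpha \le
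  p$ and a continuous function $f_\alpha$ such that $p_\alpha$ forces
  that $x_\alpha = f_\alpha(g \res \dom p_\alpha)$. By $\CH$ and the
  $\Delta$-system lemma, there is a set $W \subseteq \omega_2$ of
  cardinality $\aleph_2$ such that the domains of the conditions
  $p_\alpha$, for $\alpha \in W$, form a $\Delta$-system with root $R
  \supseteq \dom p$. We can assume that the pairwise disjoint sets
  $S_\alpha = \dom p_\alpha \setminus R$ all have the same cardinality
  $\nu \le \omega$, and we fix bijections identifying them with $\nu$.
  Under these identifications, there are only $\aleph_1$ possibilities
  for $(p_\alpha \res R, p_\alpha \res S_\alpha, f_\alpha)$, so we can
  assume that this triple has the same value $(r, c, f)$ for all $\alpha
  \in W$. Then $r \le p$ and $f \colon [r] \times [c] \to \Cantor$.

  A \emph{shape} is a condition $b \le c$ with domain $\nu$. For $\alpha
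  \in W$, let $b^\alpha$ be the copy of $b$ on $S_\alpha$, and let
  $g^\alpha$ be the copy of $g \res S_\alpha$ on $\nu$. Set $\rho = g
  \res R$. Then
  \begin{equation} \label{reading}
    r \cup c^\alpha \text{ forces that } x_\alpha = f(\rho, g^\alpha).
  \end{equation}

  \begin{lemma} \label{nonconstant}
    If $b$ is a shape, then $r$ forces that $f(\rho, \cdot)$ is not
    constant on $[b]$.
  \end{lemma}

  \begin{proof}
    Suppose that some $q \le r$ forces that it is constant, and fix
    distinct $\alpha, \beta \in W$ for which $S_\alpha$ and $S_\beta$
    are disjoint from $\dom q$. By \eqref{reading}, the condition $q
    \cup b^\alpha \cup b^\beta$ forces that $x_\alpha = x_\beta$,
    contradicting injectivity.
  \end{proof}

  We next determine the messages to be sent. Fix injections $a_\xi
  \colon \N \times 4 \to W$ with pairwise disjoint ranges, for $\xi <
  \omega_2$. As $M_{a_\xi}$ is forced to be in $V$, there are conditions
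  $q_\xi \le r \cup \bigcup_{n,i} c^{a_\xi(n,i)}$ and sequences $m_\xi
  \in \N^\N$ such that $q_\xi$ forces that $M_{a_\xi} = m_\xi$. By $\CH$
  and the $\Delta$-system lemma again, there is a set $Z \subseteq
  \omega_2$ of cardinality $\aleph_2$ such that the domains of the
  conditions $q_\xi$, for $\xi \in Z$, form a $\Delta$-system with root
  $R' \supseteq R$. After discarding countably many $\xi$, we can assume
  that the sets $S_{a_\xi(n,i)}$ are disjoint from $R'$. After thinning
  $Z$ once more, we obtain a condition $r'$, a sequence $m \in \N^\N$,
  and shapes $c_{n,i}$ such that
  \[
    q_\xi \res R' = r', \qquad m_\xi = m, \qquad
    q_\xi \res S_{a_\xi(n,i)} = c_{n,i}^{a_\xi(n,i)}
  \]
  for all $\xi \in Z$, $n \in \N$, and $i < 4$.

  We now choose $A$. An \emph{$(n,i)$-box} is a shape obtained from
  $c_{n,i}$ by replacing each of finitely many of its trees with the
  subtree of nodes comparable with some given node. There are countably
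  many $(n,i)$-boxes $b$, and the corresponding sets $[b]$ form a basis
  for $[c_{n,i}]$. Injectively assign to each triple $(n, i, b)$, where
  $b$ is an $(n,i)$-box, an ordinal $\beta(n,i,b) \in W$ for which
  $S_{\beta(n,i,b)} \cap R' = \emptyset$. Let $A$ be the set of these
  ordinals, and let $u$ be a name for $U(A)$. There is a condition
  \[
    q \le r' \cup \bigcup_{n,i,b} b^{\beta(n,i,b)}
  \]
  with the following properties for all $\beta = \beta(n,i,b) \in A$:
  \begin{enumerate}
    \item[(a)] There is a number $E_\beta$ such that $q$ forces that
      $x_\beta$ has an index in $u$ which is at most $E_\beta$.
    \item[(b)] For each $E \in \N$, there is a number $L_{\beta,E}$ such
      that $q$ forces that if $e \le E$ and $\Phi_e^u$ agrees with
      $x_\beta$ below $L_{\beta,E}$, then $\Phi_e^u = x_\beta$.
    \item[(c)] For each $(n,i)$-box $b'$, there exist an $(n,i)$-box
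      $b'' \le b'$ and a number $N'$ such that $q$ forces that $f(\rho,
      w) \res N' \neq x_\beta \res N'$ for all $w \in [b'']$.
  \end{enumerate}
  This is an application of Lemma \ref{fusion}(3) to countably many
  requirements. For (a) and (b), it is forced that every sufficiently
  large number works. For (c), order the pairs consisting of a box and a
  number by shrinking the box and increasing the number. The set of
  pairs that work is forced to be open, and it is forced to be dense by
  Lemma \ref{nonconstant} and the continuity of $f$.

  As $\dom q$ is countable, there exists $\xi \in Z$ for which $\dom
  q_\xi \cap \dom q = R'$. Set $a = a_\xi$ and
  \[
    q^* = q \cup \bigl(q_\xi \res (\dom q_\xi \setminus R')\bigr).
  \]
  Then $q^*$ extends both $q$ and $q_\xi$, so it forces that $M_a = m$,
  and its restriction to $S_{a(n,i)}$ is still the copy of $c_{n,i}$. It
  remains to write the messages, for which we use the following step.

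  \begin{lemma} \label{deflection}
    Suppose that $b$ is an $(n,i)$-box, $\beta = \beta(n,i,b)$, and $N
    \in \N$. Then there exist a shape $d$ with $d^\beta \le q \res
    S_\beta$, an $(n,i)$-box $b''$ strictly below $b$, and $N' > N$ such
    that every common extension of $q$ and $d^\beta$ forces that
    \[
      N \le \Delta(f(\rho, w), x_\beta) < N'
      \quad \text{for all } w \in [b''].
    \]
  \end{lemma}

  \begin{proof}
    Let $d_0 \le b$ be the shape for which $d_0^\beta = q \res S_\beta$,
    and fix $w_0 \in [d_0]$. As $f$ is uniformly continuous, there is an
    $(n,i)$-box $b' \le b$ with $w_0 \in [b']$ such that the function $w
    \mapsto f(\rho', w) \res N$ is constant on $[b']$ for every $\rho'
    \in [r]$. This remains true in $V[G]$. The coordinatewise
    intersection $d$ of $d_0$ and $b'$ is a shape, since it is obtained
    by restricting finitely many trees of $d_0$ to nodes along $w_0$.
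    Apply (c) to obtain $b'' \le b'$ and $N'$, where we can assume that
    $N' > N$.

    Every common extension of $q$ and $d^\beta$ forces that $g^\beta \in
    [b']$, so \eqref{reading} gives the lower bound on $\Delta(f(\rho,
    w), x_\beta)$, and (c) gives the upper bound. It also forces that
    $g^\beta \in [b] \setminus [b'']$, so $b'' \neq b$.
  \end{proof}

  For each $n \in \N$, define $k_n = (E, L)$ by
  \[
    E = \max_{i < 2} E_{\beta(n,i,c_{n,i})}
    \quad \text{and} \quad
    L = \max_{i < 2} L_{\beta(n,i,c_{n,i}), E}.
  \]
  Fix $n \in \N$, and set $T = \code{(m(n), k_{n+1})}$. We carry out a
  construction in rounds $t = 0, \ldots, T$, during which we update
  $(n,i)$-boxes $b_i$ for $i < 4$, as well as a number $N$. Initially,
  $b_i = c_{n,i}$ and $N$ is the second entry of $k_n$. At any point,
  the \emph{target} of $i$ is the ordinal $\beta(n,i,b_i)$.

  In round $t$, let $i$ and $i'$ be the active indices, labeled so that
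  $i < i'$ if $t < T$, and $i > i'$ if $t = T$. Let $\gamma$ and
  $\gamma'$ be the targets of the other two indices. Set
  \[
    N_0 = \max \{N, E_\gamma, E_{\gamma'}\},
  \]
  and apply Lemma \ref{deflection} to $b_i$ and $N_0$. Record the
  resulting shape for the target of $i$, replace $b_i$ with the
  resulting box, and call the resulting number $N_1$. Then set
  \[
    N_2 = \max \bigl(\{N_1\} \cup
      \{L_{\gamma,E} \mid E \le N_1\} \cup
      \{L_{\gamma',E} \mid E \le N_1\}\bigr),
  \]
  and apply Lemma \ref{deflection} to $b_{i'}$ and $N_2$. Record the
  resulting shape for the target of $i'$, replace $b_{i'}$ with the
  resulting box, and call the resulting number $N_3$. Finally, replace
  $N$ with $N_3$.

  Perform this construction for every $n \in \N$. As the boxes strictly
  decrease, at most one shape is recorded for each $\beta \in A$. Let
  $q^{**}$ be the extension of $q^*$ obtained by placing the recorded
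  shape on each such $S_\beta$, and the final value of $b_i$ in the
  $n$th construction on each $S_{a(n,i)}$. The sets involved are
  pairwise disjoint, and $q^{**}$ is a condition because supports are
  allowed to be countably infinite.

  To see that $q^{**}$ is as desired, suppose that it is in $G$, fix $n
  \in \N$, and set $y_i = x_{a(n,i)}$. By \eqref{reading}, $y_i$ is of
  the form $f(\rho, w)$, where $w \in [b_i]$ for every value that $b_i$
  took in the $n$th construction. We show, by induction on $t \le T$,
  that the computation of $\Psi(u, (y_i)_{i < 4}, k_n)$ reaches round
  $t$ with a key $(E, L)$ such that
  \begin{equation} \label{invariant}
    E_\beta \le E \quad \text{and} \quad L_{\beta,E} \le L \le N
  \end{equation}
  for both targets $\beta$ of the active indices, where the targets and
  $N$ are those at the start of round $t$ of the construction.

  The case $t = 0$ holds by the definition of $k_n$. Suppose that
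  \eqref{invariant} holds in round $t$, and let $\beta$ and $\beta'$ be
  the targets of $i$ and $i'$ at the start of this round. Lemma
  \ref{deflection} ensures that
  \[
    L \le N_0 \le \Delta(y_i, x_\beta) < N_1 \le N_2 \le
      \Delta(y_{i'}, x_{\beta'}) < N_3.
  \]
  In particular, $y_i \res L = x_\beta \res L$. So the search for $e$
  associated with $i$ succeeds by (a), and it returns an index of
  $x_\beta$ by (b). Hence $\delta_i = \Delta(y_i, x_\beta)$, and
  likewise $\delta_{i'} = \Delta(y_{i'}, x_{\beta'})$. If $t = T$, then
  the larger active index deviates first, so the procedure halts with
  output $T$. If $t < T$, then it continues with the key $(\delta_i,
  \delta_{i'})$. As $E_\gamma \le N_0 \le \delta_i < N_1$, it follows
  that $L_{\gamma, \delta_i} \le N_2 \le \delta_{i'} < N_3$, and the
  same holds of $\gamma'$. This is \eqref{invariant} for round $t + 1$.
\end{proof}

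\section{Shattered antichains} \label{shattered}

We can now prove the basis theorem for large antichains:

\begin{proof}[Proof of Theorem \ref{main:basis}]
  Work in $V[G]$. Suppose that $Y$ shatters an antichain $X$ of
  cardinality at least $\aleph_2$, and fix a real $z$. For each
  non-empty countable set $B \subseteq X$, fix $u_B \in Y$ for which $B
  = \{x \in X \mid x \leT u_B\}$. Fix injective families
  $(x_\alpha)_{\alpha < \omega_2}$ and $(d_t)_{t \in \N^4}$ of elements
  of $X$.

  Given a function $a \colon \N \times 4 \to \omega_2$, we will define
  reals $v_a, w_a \in Y$ and a sequence $M_a \in \N^\N \cap V$. The
  auxiliary objects below also depend on $a$. First, set $v_a = u_B$,
  where
  \[
    B = \{x_{a(n,i)} \mid n \in \N \text{ and } i < 4\} \cup
      \{d_t \mid t \in \N^4\}.
  \]
  Let $e(n)$ be an index of $\bigoplus_{i < 4} x_{a(n,i)}$ in $v_a$, fix
  $h \in \N^\N \cap V$ such that $e(n) < h(n)$ for all $n \in \N$, and
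  define finite sets $J_n \subseteq \N^4$ by
  \[
    J_n = \{n\} \times 2 \times h(n+1) \times 2^{(n+1)^2},
  \]
  where each natural number is identified with its set of predecessors.
  Fix functions $\iota_n \colon J_n \to \N$ such that $\iota_n(t)$ is an
  index of $d_t$ in $v_a$. Each $\iota_n$ is finite, and therefore in
  $V$. By Lemma \ref{fusion}(2), there is a sequence $(\Sigma_n)_{n \in
  \N} \in V$, where $\Sigma_n$ is a list of $2^{n^2}$ functions from
  $J_n$ to $\N$, as well as numbers $j(n) < 2^{n^2}$, such that $\iota_n
  = \Sigma_n(j(n))$ for all $n \in \N$.

  Next, set
  \[
    t_n = (n, z(n), e(n+1), j(n+1)) \in J_n,
  \]
  as well as $w_a = u_C$, where $C = \{d_{t_n} \mid n \in \N\}$. Then
  $t_n$ is the unique $t \in J_n$ for which $d_t \leT w_a$. Fix $E \in
  \N^\N \cap V$ such that each $d_{t_n}$ has an index in $w_a$ which is
  at most $E(n)$. As the sets $J_n$ are finite, there exists $L \in
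  \N^\N \cap V$ such that, for all $n \in \N$ and $t \in J_n$,
  \begin{equation} \label{test}
    t = t_n \iff \Phi_{e'}^{w_a} \text{ agrees with } d_t
      \text{ below } L(n) \text{ for some } e' \le E(n).
  \end{equation}
  Finally, define $M_a(n) = \code{(\Sigma_n, E(n), L(n))}$, noting that
  $M_a \in V$.

  Set $U(A) = u_{\{x_\alpha \mid \alpha \in A\}}$, and appeal to Theorem
  \ref{guessing} to obtain $A$, $a$, and $(k_n)_{n \in \N}$. We claim
  that $z \leT U(A) \oplus v_a \oplus w_a$. As the triple $(e(0), j(0),
  k_0)$ can be built into the reduction, it is enough to describe a
  uniform procedure that uses these three oracles to compute $z(n)$ and
  $(e(n+1), j(n+1), k_{n+1})$ from $(e(n), j(n), k_n)$.

  The number $e(n)$ lets us compute the quadruple $(x_{a(n,i)})_{i < 4}$
  from $v_a$. Running $\Psi$ on $U(A)$, this quadruple, and $k_n$ then
  yields $\Sigma_n$, $E(n)$, $L(n)$, and $k_{n+1}$. From $\Sigma_n$ and
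  $j(n)$ we obtain $\iota_n$ and its domain $J_n$, so we can compute
  $d_t \res L(n)$ from $v_a$ for all $t \in J_n$. Now search for $t \in
  J_n$ and $e' \le E(n)$ such that $\Phi_{e'}^{w_a}$ agrees with $d_t$
  below $L(n)$. By \eqref{test}, this search succeeds and returns $t_n$,
  whose last three entries are $z(n)$, $e(n+1)$, and $j(n+1)$.
\end{proof}

The failure of Sacks's conjecture follows:

\begin{proof}[Proof of Theorem \ref{main:failure}]
  Work in $V[G]$, where $2^{\aleph_0} \ge \aleph_2$, and suppose that
  $\pi$ is an embedding of $P_3$ into $\leT$. Fix a real $c$, and set $D
  = \Cantor \setminus \{c\}$. Then $\pi[D]$ is an antichain of
  cardinality continuum, and it is shattered by $\pi[D^\N]$. Theorem
  \ref{main:basis} therefore yields $s_0, s_1, s_2 \in D^\N$ for which
  \[
    \pi(c) \leT \pi(s_0) \oplus \pi(s_1) \oplus \pi(s_2) \leT
      \pi((s_0, s_1, s_2)).
  \]
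  But $c$ is not below the triple $(s_0, s_1, s_2)$ in $P_3$, a
  contradiction.
\end{proof}

\section{Embeddings} \label{embeddings}

A \emph{schedule} for a partial order $P$ consists of reals $c_p$ and
finite sets $F_s(p) \subseteq P$, for $p \in P$ and $s \in \N$, with the
following properties, where $F_s(Q) = \bigcup_{p \in Q} F_s(p)$:
\begin{enumerate}
  \item[(S1)] $p \in F_s(p) \subseteq F_{s+1}(p)$ and $\bigcup_s F_s(p)
    = \{q \in P \mid q \le p\}$.
  \item[(S2)] If $q \in F_s(p)$, then $F_s(q) \subseteq F_s(p)$.
  \item[(S3)] For each finite set $Q \subseteq P$, there are infinitely
    many $s \in \N$ for which the map $q \mapsto c_q \res s$ is
    injective on $F_s(Q)$.
\end{enumerate}
Theorem \ref{main:embedding} is an immediate consequence of the next two
lemmas. The first combines two devices that go back to Sacks
\cite{Sacks61, Sacks63}: building a perfect set of independent reals by
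finite extensions, and coding predecessors into the columns of a real up
to finite error.

\begin{lemma} \label{coding}
  Every partial order with a schedule embeds into $\leT$.
\end{lemma}

\begin{proof}
  Fix a computable bijection $\langle \cdot, \cdot \rangle \colon \N^2
  \to \N$ such that $\langle j, k \rangle > k$ whenever $j \ge 1$. An
  \emph{$(s, \ell)$-diagram} consists of a set $H \subseteq 2^s$,
  strings $\pi_\sigma \in 2^\ell$ for $\sigma \in H$, and a partial
  function $\gamma \colon H \times \{1, \ldots, s\} \to H$. Given such a
  diagram, an ordinal $\ell'$ with $\ell \le \ell' \le \omega$, and
  functions $\tau_\sigma \colon [\ell, \ell') \to 2$ for $\sigma \in H$,
  define $\hat{\tau}_\sigma \colon \ell' \to 2$ by recursion on $n =
  \langle j, k \rangle$:
  \[
    \hat{\tau}_\sigma(n) =
    \begin{cases}
      \pi_\sigma(n) & \text{if } n < \ell, \\
      \hat{\tau}_{\gamma(\sigma, j)}(k) & \text{if } n \ge \ell
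        \text{ and } \gamma(\sigma, j) \text{ is defined}, \\
      \tau_\sigma(n) & \text{otherwise}.
    \end{cases}
  \]
  Extending the functions $\tau_\sigma$ extends the functions
  $\hat{\tau}_\sigma$.

  We construct numbers $0 = \ell_0 < \ell_1 < \cdots$ and functions
  $\tau_\sigma \colon [\ell_s, \ell_{s+1}) \to 2$ for $\sigma \in 2^s$.
  At stage $s$, begin with empty functions, and treat in turn each of
  the finitely many \emph{tasks}, where a task consists of an $(s,
  \ell_s)$-diagram, strings $\sigma_0 \in H$ and $\sigma_1 \in 2^s
  \setminus H$, and a number $e \le s$. To treat a task, fix a number $n
  \ge \ell_s$ of the form $\langle 0, k \rangle$ beyond the current
  common domain. If the functions $\tau_\sigma$, for $\sigma \in H$,
  have finite extensions for which $\Phi_e^{\hat{\tau}_{\sigma_0}}(n)$
  converges, then adopt these extensions, and extend $\tau_{\sigma_1}$
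  so that its value at $n$ differs from that of the computation. In
  either case, pad all of the functions to a common domain. Once every
  task has been treated, pad them to a non-empty common domain $[\ell_s,
  \ell_{s+1})$.

  Now suppose that $P$ has a schedule. For each $p \in P$, fix a finite
  or infinite list $p^1, p^2, \ldots$ of its strict predecessors. Define
  reals $x_p$, simultaneously for all $p \in P$, by recursion on $n =
  \langle j, k \rangle \in [\ell_s, \ell_{s+1})$:
  \[
    x_p(n) =
    \begin{cases}
      x_{p^j}(k) & \text{if } 1 \le j \le s \text{ and } p^j
        \text{ exists and is in } F_s(p), \\
      \tau_{c_p \res s}(n) & \text{otherwise}.
    \end{cases}
  \]
  By (S1), the $j$th column of $x_p$ differs only finitely from
  $x_{p^j}$. It follows that $x_q \leT x_p$ whenever $q \le p$.

  Suppose, towards a contradiction, that $p' \not\le p$ and
  $\Phi_e^{x_p} = x_{p'}$. By (S3), there exists $s \ge e$ for which $q
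  \mapsto c_q \res s$ is injective on $F_s(\{p, p'\})$. Set $H = \{c_q
  \res s \mid q \in F_s(p)\}$. For $q \in F_s(p)$, set $\pi_{c_q \res s}
  = x_q \res \ell_s$, and set $\gamma(c_q \res s, j) = c_{q^j} \res s$
  whenever $1 \le j \le s$ and $q^j \in F_s(q)$. Injectivity and (S2)
  ensure that this is a diagram and $c_{p'} \res s \notin H$. Consider
  the task given by this diagram, $\sigma_0 = c_p \res s$, $\sigma_1 =
  c_{p'} \res s$, and $e$, and let $n$ be the number used to treat it.

  By induction on the argument, $\hat{\tau}_{c_q \res s} = x_q \res
  \ell_{s+1}$ for all $q \in F_s(p)$. Moreover, if each $\tau_{c_q \res
  s}$ is extended by $x_q \res [\ell_{s+1}, \omega)$, then the function
  that the diagram produces at $c_q \res s$ is $x_q$ itself, since the
  copying described by $\gamma$ continues at all later stages. As
  $\Phi_e^{x_p}(n)$ converges, it follows that the extensions sought in
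  the task existed. But then $\Phi_e^{x_p}(n) \neq \tau_{\sigma_1}(n) =
  x_{p'}(n)$, a contradiction.
\end{proof}

\begin{lemma} \label{schedule}
  Every locally countable partial order $P$ of cardinality at most $\dd$
  has a schedule.
\end{lemma}

\begin{proof}
  Enumerate $P$ in order type $|P|$, and let $P_\xi$ be the downward
  closure of the first $\xi$ points. Then $P_{\xi+1} \setminus P_\xi$ is
  countable, and $|P_\xi| < \dd$ for all $\xi < |P|$. We recursively
  construct schedules for the sets $P_\xi$, each extending the earlier
  ones, with the following additional property:
  \begin{enumerate}
    \item[(S4)] For all $p$ and $t \in \N$, if $s$ is sufficiently
      large, then $c_q$ takes the value $1$ somewhere in the interval
      $(t, s)$ for every $q \in F_s(p)$.
  \end{enumerate}
  At limit stages, we simply take unions.

  Given the schedule for $P_\xi$, let $p_0, p_1, \ldots$ be a finite or
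  infinite injective list of $P_{\xi+1} \setminus P_\xi$. Fix finite
  sets $\emptyset = Q_0 \subseteq Q_1 \subseteq \cdots$ whose union is
  the set of points of $P_\xi$ lying below some $p_j$. For each finite
  set $Q \subseteq P_\xi$, properties (S3) and (S4) yield an increasing
  function $g_Q \colon \N \to \N$ such that, for all $t \in \N$, there
  exists $s \in (t, g_Q(t)]$ with the following property:
  \begin{itemize}
    \item[($*$)] The strings $c_q \res s$, for $q \in F_s(Q \cup Q_t)$,
      are pairwise distinct, and each takes the value $1$ somewhere in
      $(t, s)$.
  \end{itemize}
  As there are fewer than $\dd$ such sets $Q$, there is a strictly
  increasing sequence $(t_k)_{k \in \N}$ that is not eventually
  dominated by any of the functions $k \mapsto g_Q^{2k}(0)$, where the
  exponent denotes iteration. By (S4), after increasing the numbers
  $t_k$, we can also assume that if $s > t_k$ and $q \in F_s(Q_k)$, then
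  $c_q$ takes the value $1$ somewhere in $(k, s)$.

  For each $Q$, there are infinitely many $k$ with $g_Q(t_k) \le
  t_{k+1}$. Indeed, if $t_{k+1} < g_Q(t_k)$ for all $k \ge k_0$, then
  the fact that $g_Q(t) > t$ for all $t$ ensures that $t_k \le
  g_Q^{t_{k_0} + k - k_0}(0) \le g_Q^{2k}(0)$ for all sufficiently large
  $k$.

  Let $c_{p_j}$ take the value $1$ exactly at $j$ and at the numbers
  $t_k > j$. Let $m(s)$ be the largest $k$ with $t_k < s$, or $0$ if
  there is no such $k$. For $p \in P_{\xi+1} \setminus P_\xi$, define
  \[
    F_s(p) = \{p\} \cup \{p_j \mid j < m(s) \text{ and } p_j \le p\}
      \cup F_s(\{q \in Q_{m(s)} \mid q \le p\}).
  \]
  Properties (S1) and (S2) are immediate. For (S4), note that $c_p$
  takes the value $1$ infinitely often and $m(s) \to \infty$. Moreover,
  if $m(s) = k > 0$, then $c_{p_j}(t_k) = 1$ for all $j < k$, where $k
  \le t_k < s$, and $c_q$ takes the value $1$ somewhere in $(k, s)$ for
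  all $q \in F_s(Q_k)$.

  For (S3), suppose that $Q \subseteq P_\xi$ and $Q' \subseteq P_{\xi+1}
  \setminus P_\xi$ are finite. There are arbitrarily large $k$ for which
  $Q' \subseteq \{p_j \mid j < k\}$ and $g_Q(t_k) \le t_{k+1}$. Given
  such a $k$, fix $s \in (t_k, t_{k+1}]$ satisfying ($*$) at $t = t_k$.
  Then $m(s) = k$, so
  \[
    F_s(Q \cup Q') \subseteq \{p_j \mid j < k\} \cup
      F_s(Q \cup Q_{t_k}).
  \]
  The strings $c_{p_j} \res s$, for $j < k$, are pairwise distinct and
  vanish on $(t_k, s)$. By ($*$), the strings associated with the
  remaining points are pairwise distinct and do not vanish there. Hence
  $q \mapsto c_q \res s$ is injective on $F_s(Q \cup Q')$.
\end{proof}

\end{document}
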